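\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{bfthm}{Theorem of Brown and Foster}
\newtheorem*{detect}{Curve Detection}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\DM}{\mathbf{DM}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cone}{Cone}

\title{Curve Detection and Analytic Contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

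\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a complete non-Archimedean field of characteristic zero, such as $\mathbb Q_p$. We prove that the Berkovich analytification of a smooth rationally connected $K$-variety is contractible, and that a rationally connected fibration between smooth varieties induces a homotopy equivalence. This answers a question of Brown and Foster in mixed characteristic, and it extends the theorem of de Fernex, Koll\'ar, and Xu on dual complexes of degenerations. The main step deduces the vanishing of the torsion cohomology of an analytification from a property of one-cycles that does not involve the absolute value. That property follows from a recent theorem of Hu and Wu on complex varieties.
\end{abstract}

\section{Introduction}

The following notation is used throughout:
\begin{center}
\begin{tabular}{ll}
$K$ & field of characteristic zero, complete for a nontrivial\\
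    & non-Archimedean absolute value, with arbitrary residue field\\
$\CC_K$ & completion of an algebraic closure of $K$\\
$C$ & a field with the same properties as $K$ that is algebraically closed\\
$G_F$ & absolute Galois group of a field $F$\\
$X^\an$ & topological space underlying the Berkovich analytification of $X$\\
$\Lambda$ & $\ZZ/\ell\ZZ$, for a prime $\ell$ that may equal the residue characteristic
\end{tabular}
\end{center}
Varieties are quasi-projective and geometrically integral. A smooth variety is \textbf{rationally connected} if it is geometrically birational to a smooth projective rationally connected variety.

Faber's Ramified Approximation theorem \cite{Faber} treats a Galois-invariant disk as a fixed point of $G_K$ in the tree $\PP^{1,\an}_{\CC_K}$. He applies it to semistable reduction and points out that the method is confined to dimension one. Rationally connected varieties are the natural counterparts of $\PP^1$ in higher dimension. Are their analytifications contractible, as the tree is?

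In residue characteristic zero, de Fernex, Koll\'ar, and Xu proved that the dual complex of a degeneration of rationally connected varieties is contractible \cite[Thm.~4]{dFKX}. Their work led to the following result.

\begin{bfthm}[{\cite{BF}}]
Let $K=k(\!(t)\!)$, with $k$ algebraically closed of characteristic zero. A surjective morphism of smooth projective $K$-varieties with rationally connected general fiber induces a homotopy equivalence of analytifications.
\end{bfthm}

These proofs, like that of Burke's recent generalization \cite{Burke}, use resolution of models and the minimal model program. Outside residue characteristic zero those tools are available only in low dimension; see \cite{Nakamura} for an example of their use. Brown and Foster ask whether their theorem holds over other non-Archimedean fields. It does for projective space \cite[Thm.~6.1.5]{Ber90} and for projective bundles \cite{Shen}. Cohomology with rational coefficients is controlled by weights \cite{Ber00,Vezzani}, but this says nothing about torsion. For example, the dual complex of a degenerating Enriques surface can be $\mathbb{RP}^2$.

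We answer the question for all fields of characteristic zero.

\begin{thmA}
If $X$ is a smooth rationally connected variety over $K$, then $X^\an$ is contractible.
\end{thmA}

\begin{thmB}
Let $f\colon X\to Y$ be a dominant morphism of smooth $K$-varieties whose generic fiber is a rationally connected variety. Then $f^\an\colon X^\an\to Y^\an$ is a homotopy equivalence.
\end{thmB}

There is no condition on the dimension, the residue characteristic, or the reduction type. Theorem~A applies to every smooth Fano variety over $\mathbb Q_p$. To our knowledge it is new even for Fano hypersurfaces of large dimension. Here are two consequences.

\begin{corollary}
Suppose $K$ is discretely valued. Let $\mathcal X$ be a regular proper model of a smooth projective rationally connected $K$-variety $X$, with strict normal crossings special fiber. Then the dual complex of the special fiber is contractible.
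\end{corollary}

\begin{proof}
The dual complex is a retract of $X^\an$ \cite[\S3]{MN}.
\end{proof}

On the line, the Galois-invariant disks form a subtree. The next result is a higher-dimensional version of this fact. It applies in particular to the wild inertia group.

\begin{corollary}
\label{cor:fixed}
Let $X$ be a smooth projective rationally connected $K$-variety, and let $H\subset G_K$ be a closed pro-$\ell$ subgroup. The fixed locus of $H$ in $X_{\CC_K}^\an$ is nonempty and has the $\Lambda$-cohomology of a point.
\end{corollary}

\begin{proof}
The space $X_{\CC_K}^\an$ is the inverse limit of the compact spaces $X_L^\an$, for $L/K$ finite Galois. Each of them is contractible, and $H$ acts on it through a finite $\ell$-group. By Smith's theorem \cite[III.7]{Bredon}, each fixed locus is nonempty and $\Lambda$-acyclic. Both properties pass to inverse limits of compact Hausdorff spaces.
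\end{proof}

We now describe the main tool. For a smooth projective variety $Y$ over an algebraically closed field, let $\kappa(Y)$ be the cone of the cycle map from the higher Chow complex of one-cycles to \'etale homology, both with coefficients in $\Lambda$. The precise definition is in \S\ref{sec:motives}.

\begin{detect}
Let $X$ be a smooth projective variety over $C$. Suppose that the projection induces a quasi-isomorphism
\[
\kappa(X_k\times B)\longrightarrow\kappa(B)
\]
for every algebraically closed field $k\supset C$ and every smooth projective connected curve $B$ over $k$. Then $H^i(X^\an,\Lambda)=0$ for all $i>0$.
\end{detect}

The hypothesis does not mention the absolute value, so it can be checked over the complex numbers. For rationally connected $X$ we deduce it from a theorem of Hu and Wu \cite{HW}, stated below as Theorem~\ref{thm:HW}. Theorems~A and~B therefore rest on that recent preprint. Curve Detection does not.

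The proof of Curve Detection uses valued fields all of whose finite extensions are unramified and whose residue fields are pseudo algebraically closed. We call them test fields. The cohomology of $X^\an$ satisfies descent for proper maps that are surjective on points over test fields. On the other hand, birational motives cannot tell a test field from the function field of a curve. We show this by combining a Bertini theorem for Gauss valuations with Suslin's rigidity argument \cite{Suslin} and Kuhlmann's model theory of tame fields \cite{Kuhlmann}. The use of Kuhlmann's theory in place of good models has a precedent in the work of Kartas on rational points \cite{Kartas}. A motivic realization through Berkovich spaces, with rational coefficients, is due to Vezzani \cite{Vezzani}.

We do not treat fields of positive characteristic, nor the fixed locus of the full Galois group. We expect the following.

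\begin{conjecture}
Let $X$ be a smooth projective separably rationally connected variety over a complete non-Archimedean field $K$ of any characteristic. The fixed locus in $X_{\CC_K}^\an$ of every closed subgroup of $G_K$ is contractible.
\end{conjecture}

Topological preliminaries are collected in \S\ref{sec:prelim}. We study test fields in \S\ref{sec:test} and birational motives in \S\ref{sec:motives}. Curve Detection is proved in \S\ref{sec:detection}, Theorem~A in \S\ref{sec:rc}, and Theorem~B in \S\ref{sec:fibrations}.

\section{Preliminaries on analytic spaces}
\label{sec:prelim}

Cohomology of a topological space means sheaf cohomology. We use two results from the literature.

\begin{theorem}[{Hrushovski--Loeser \cite[Ch.~14]{HL}}]
\label{thm:HL}
Let $X$ be a $K$-variety. Then $X^\an$ is locally contractible and has the homotopy type of a finite simplicial complex. There is a finite Galois extension $L/K$ such that $X_{\CC_K}^\an\to X_L^\an$ is a homotopy equivalence.
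\end{theorem}

In particular, the sheaf cohomology and singular cohomology of $X^\an$ agree.

\begin{theorem}[{Poineau \cite[\S3]{Poineau}}]
\label{thm:poineau}
If $A$ and $A'$ are real-valued field extensions of $C$, then the tensor product norm on $A\otimes_C A'$ is multiplicative. If $C'/C$ is a complete extension and $W$ is a $C$-scheme of finite type, then sending $w$ to the tensor product norm on $\cH(w)\otimes_C C'$ defines a continuous section of $W_{C'}^\an\to W^\an$.
\end{theorem}

This section is natural in $W$. It is also compatible with isometric automorphisms of $C'$ that preserve $C$.

An extension $F/k$ of fields of characteristic zero is \textbf{regular} if $k$ is algebraically closed in $F$. Equivalently, $G_F\to G_k$ is surjective.

\begin{lemma}
\label{lem:section}
Let $F/K$ be a regular extension, with $F$ henselian and real-valued. Let $Y$ be a $K$-scheme of finite type with $Y(F)\ne\varnothing$. For every $K$-scheme $W$ of finite type, the projection $(Y\times W)^\an\to W^\an$ has a continuous section, and these sections are natural in $W$.
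\end{lemma}

\begin{proof}
Let $\CC_F\supset\CC_K$ be the completion of an algebraic closure of $F$, and fix $y\in Y(F)$. Consider the composition
\[
W_{\CC_K}^\an\longrightarrow W_{\CC_F}^\an\longrightarrow (Y\times W)^\an.
\]
The first map is the section of Theorem~\ref{thm:poineau}, and it is $G_F$-equivariant. The second is induced by $y$, and it is $G_F$-invariant. Since $G_F\to G_K$ is onto, the composition factors through $W_{\CC_K}^\an/G_K=W^\an$ \cite[Cor.~1.3.6]{Ber90}.
\end{proof}

\begin{lemma}
\label{lem:open}
Let $X$ be a smooth separated $K$-scheme of finite type, and let $U\subset X$ be a dense open subscheme. Then $U^\an\to X^\an$ is a weak homotopy equivalence and induces an isomorphism on $H^*(-,\Lambda)$.
\end{lemma}

\begin{proof}
By first removing the singular locus of $Z=X\smallsetminus U$ and using noetherian induction, we may assume that $Z$ is smooth. We claim that $X^\an$ has a basis of open sets $N$ for which $N\smallsetminus Z^\an\to N$ is a homotopy equivalence. The first assertion then follows from McCord's theorem \cite[Thm.~6]{McCord}. The second follows from the Leray spectral sequence and homotopy invariance of cohomology.

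Zariski locally, $X$ and $Z\times\mathbb A^c$ have a common \'etale neighborhood of $Z=Z\times 0$ that is trivial over $Z$ \cite[\S3.2]{MV}. An \'etale map that preserves the completed residue field at a point is a local isomorphism there \cite[Thm.~3.4.1]{Ber93}. So we may take $X=Z\times\mathbb A^c$, with $Z$ affine, $c\ge1$, and coordinates $t_1,\dots,t_c$.

Points of $Z^\an$ have a basis of neighborhoods $N$ consisting of the points that lie over an open subset of $Z^\an$ and satisfy $\max_a|t_a|<r$. For $\xi\in N$ and $0\le\rho\le r/2$, define a point $h_\rho(\xi)$ by
\[
|g(h_\rho(\xi))|=\max_\nu\left|\frac{\partial^\nu g}{\nu!}(\xi)\right|\rho^{|\nu|},\qquad g\in\mathcal O(Z)[t].
\]
This is continuous in $(\xi,\rho)$ and preserves the projection to $Z^\an$. Moreover $h_0=\mathrm{id}$ and $|t_a(h_\rho(\xi))|=\max(|t_a(\xi)|,\rho)$. Hence $h_{r/2}$ is a homotopy inverse to the inclusion of $N\smallsetminus Z^\an$.
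\end{proof}

\section{Test fields}
\label{sec:test}

Valued fields in this section may have any rank, and they contain $C$ as a valued subfield. We write $\tilde F$ for the residue field of $F$ and $F^h$ for its henselization. A finite extension is unramified if its degree equals its separable residue degree. A field is pseudo algebraically closed (PAC) if every geometrically integral variety over it has a rational point.

\begin{definition}
A valued field $F$ is \textbf{inertia-free} if it is henselian and all of its finite extensions are unramified. It is a \textbf{test field} if, in addition, $\tilde F$ is PAC.
\end{definition}

A henselian field is inertia-free exactly when $G_F\to G_{\tilde F}$ is an isomorphism. Such a field is tame in the sense of \cite{Kuhlmann}, its value group is divisible, and its residue field is perfect.

The class of test fields is closed under ultraproducts. Indeed, being henselian and being PAC are first-order conditions \cite[\S11.3]{FJ}. So is the condition that every extension of degree $n$ be generated by a root of a monic integral polynomial with irreducible separable reduction.

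We will often use the following property of Gauss valuations. If $L/k^h$ is finite Galois, then the Gauss valuation on $L(t)$ is Galois-invariant, so it is the only extension of the Gauss valuation on $k^h(t)$. Therefore $k(t)^h/k^h$ is regular. The same holds with any number of variables.

\begin{lemma}
\label{lem:exist}
Every henselian valued field $k$ has a regular extension $F$ that is a test field. If $k$ is real-valued, then $F$ may be taken real-valued.
\end{lemma}

\begin{proof}
We describe two kinds of regular henselian extension $k'/k$. Neither changes the divisible hull of the value group.

(a) Let $L/k$ be finite Galois with group $G$. Give $L(z)=L(z_g: g\in G)$ the Gauss valuation. Let $G$ act on the coefficients and permute the variables, and set $k'=(L(z)^G)^h$. If $L_1\supset L$ is finite Galois over $k$, then $\Gal(L_1/k)$ acts on $L_1(z)$, preserves the Gauss valuation, and has fixed field $L(z)^G$. So $L_1\otimes_kk'=L_1(z)^h$ is a field, and $k'/k$ is regular. The group $G$ acts faithfully on the residue field of $L(z)$, so $Lk'/k'$ is unramified.

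(b) Suppose $k$ is inertia-free, and let $W$ be a geometrically integral $\tilde k$-variety. Write $\tilde k(W)$ as a finite separable extension of $\tilde k(t_1,\dots,t_m)$. Let $k'$ be the corresponding unramified extension of $k(t_1,\dots,t_m)^h$, for the Gauss valuation. The maps $G_{k'}\to G_{\tilde k(W)}\to G_{\tilde k}=G_k$ are onto, so $k'/k$ is regular. The variety $W$ has a point over $\tilde k'$.

Regularity is preserved in towers and in unions of chains. Apply (a) transfinitely to all $L$, and repeat this countably many times. The union is inertia-free. Next apply (b) transfinitely to all $W$, restoring the inertia-free property after each step, and again repeat countably many times. The union is a test field.
\end{proof}

Recall that $F$ is existentially closed in $F'$ if every $F$-scheme of finite type with an $F'$-point has an $F$-point. Kuhlmann proved that a tame field is existentially closed in a tame extension whenever the same is true of the value groups and of the residue fields \cite[Thm.~1.4]{Kuhlmann}.

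\begin{lemma}
\label{lem:ec}
Let $F'/F$ be a regular extension of valued fields, with $F'$ a test field.
\begin{enumerate}
\item If $F$ is a test field, then $F$ is existentially closed in $F'$.
\item If $\tilde F'/\tilde F$ is algebraic, then $F$ is a test field and $G_{F'}\to G_F$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $G_{\tilde F'}\to G_{\tilde F}$ is onto and $\tilde F$ is perfect, so $\tilde F'/\tilde F$ is regular. A PAC field is existentially closed in its regular extensions \cite[\S11.3]{FJ}. A nontrivial divisible ordered group is existentially closed in all of its extensions. Now apply Kuhlmann's theorem.

(2) The field $F$ is henselian because it is algebraically closed in $F'$. By Hensel's lemma, $\tilde F'/\tilde F$ is purely inseparable. Hence the composition $G_{F'}\to G_F\to G_{\tilde F}$ is an isomorphism. The first map is onto, so both maps are isomorphisms. Thus $F$ is inertia-free. Its residue field is then perfect, so it equals $\tilde F'$.
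\end{proof}

The next result says that restriction to a generic line does not shrink the Galois group of a Gauss point. We adapt the classical proof of Bertini's theorem, which rests on the fact that two points determine a line.

\begin{proposition}
\label{prop:bertini}
Let $P=C(t_i:i\in I)$ have the Gauss valuation, and fix an index $0\in I$. There are an algebraically closed valued field $C'\supset C$ and a valued embedding $P\subset C'(t_0)$ such that $C'(t_0)^h/P^h$ is regular.
\end{proposition}

\begin{proof}
Give the Gauss valuations to the fields
\[
S=C(\lambda_i,c_i:i\ne0),\qquad Q=S(t_0),\qquad Q_2=S(t_0,t_0').
\]
For $i\ne0$, put $t_i=\lambda_it_0+c_i$ and $t_i'=\lambda_it_0'+c_i$. The families $(t_i,t_i')_{i\in I}$ and $(\lambda_i,c_i,t_0,t_0')$ generate the same field, and so do their residues. Hence $Q_2=C(t_i,t_i':i\in I)$ has the Gauss valuation in these variables too. In particular, it contains $P$ and the isomorphic field $P'=C(t_i':i\in I)$.

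We claim that
\begin{equation}
\label{eq:onto}
G_{Q_2^h}\longrightarrow G_{P^h}\times G_{P'^h}\quad\text{is surjective.}
\end{equation}
Let $\bar P$ and $\bar P'$ be the algebraic closures. By Theorem~\ref{thm:poineau}, the tensor product norm on $\bar P\otimes_C\bar P'$ is multiplicative. It restricts to the Gauss norm on $C[t_i,t_i']$, and it is invariant under $G_{P^h}\times G_{P'^h}$. The fraction field of $\bar P\otimes_C\bar P'$ is Galois over $Q_2$ with group $G_P\times G_{P'}$. We have just seen that its decomposition group is all of $G_{P^h}\times G_{P'^h}$, which proves the claim.

Let $C'$ be an algebraic closure of $S^h$. Then $C'(t_0)^h=C'Q^h$. Suppose $L\subset C'Q^h$ is a finite extension of $P^h$. Since $Q^h/S^h$ is regular, we have $\Gal(C'Q^h/Q^h)=G_{S^h}$. So $LQ^h=NQ^h$ for some subfield $N\subset C'$.

Let $\theta$ be the automorphism of $C'(t_0,t_0')^h$ that fixes $C'$ and exchanges $t_0$ with $t_0'$. It preserves $Q_2^h$ and carries $P^h$ to $P'^h$. Therefore
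\[
LQ_2^h=NQ_2^h=\theta(L)Q_2^h.
\]
Put $d=[L:P^h]$. By \eqref{eq:onto}, the field $L\,\theta(L)\,Q_2^h$ has degree $d^2$ over $Q_2^h$. By the last display it has degree at most $d$. Thus $d=1$.
\end{proof}

\section{Birational motives}
\label{sec:motives}

Let $k$ be an algebraically closed field of characteristic zero. Write $\DM(k)$ for Voevodsky's category of effective Nisnevich motives with coefficients in $\Lambda$, with unbounded complexes allowed \cite{MVW,KS}. We view it as a stable $\infty$-category.

For a smooth $k$-scheme $U$ and an object $N$, put
\[
N^j(U)=\Hom(M(U),N[j]).
\]
Each $N^j$ is a homotopy invariant presheaf with transfers. We extend it by filtered colimits to schemes that are smooth over an extension field of $k$. For a variety $X$ with base point $x_0$, write $M(X)=\Lambda\oplus\tilde M(X)$.

Let $\mathcal T$ be the localizing subcategory generated by the twists $N(1)$. It is a tensor ideal. By the Gysin triangle, it contains the cone of $M(U)\to M(Y)$ whenever $U$ is dense and open in a smooth scheme $Y$. An object $N$ is \textbf{birational} if it receives no nonzero map from $\mathcal T$. In that case $N^j(Y)=N^j(U)$.

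Following \cite{KS}, put
\[
\nu N=\Cone\big(\underline{\Hom}(\Lambda(1),N)(1)\to N\big).
\]
By the cancellation theorem \cite{Cancel}, $\nu N$ is birational. Every map from $N$ to a birational object factors through $\nu N$. The formation of $\nu N$ commutes with extension of the base field, by passage to the colimit over smooth subalgebras.

\subsection{The motive of analytic cohomology}

Segal \cite[App.~A]{Segal} constructs a complex $A^0\to A^1\to\cdots$ of topological $\Lambda$-modules with $A^n=EB^n\Lambda$. Each $A^n$ is contractible and is a locally trivial bundle over $B^{n+1}\Lambda$ with fiber $B^n\Lambda$. So on a paracompact Hausdorff space, the sheaves of continuous maps to $A^\bullet$ form a soft resolution of the constant sheaf $\Lambda$.

For a separated $C$-scheme $V$ of finite type, let $E(V)$ be the complex of continuous maps $V^\an\to A^\bullet$. It computes $R\Gamma(V^\an,\Lambda)$, functorially in $V$.

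\begin{proposition}
\label{prop:E}
The restriction of $E$ to smooth schemes defines a birational object of $\DM(C)$, and $E^i(U)=H^i(U^\an,\Lambda)$.
\end{proposition}

\begin{proof}
We first construct transfers. Let $Z$ be a finite correspondence from $U$ to $U'$, and let $\phi\colon U'^\an\to A^n$ be continuous. Given $u\in U^\an$, choose a complete algebraically closed extension $\Omega$ of $\cH(u)$. The pullback of $Z$ to $\Omega$ is a zero-cycle $\sum m_z[z]$ with $z\in U'(\Omega)$, and each $z$ gives a point of $U'^\an$. Set
\[
(Z^*\phi)(u)=\sum m_z\,\phi(z).
\]
This is independent of $\Omega$, additive in $Z$, and compatible with composition of correspondences.

To see that $Z^*\phi$ is continuous, normalize $U$ in a finite extension that splits the components of $Z$, and resolve singularities. This gives a proper surjection $\pi\colon U_1\to U$, with $U_1$ smooth, such that $Z\circ\pi=\sum n_a[q_a]$ is a combination of graphs of morphisms. Then $(Z^*\phi)\circ\pi^\an=\sum n_a\,\phi\circ q_a^\an$ is continuous. Since $\pi^\an$ is a closed surjection, $Z^*\phi$ is continuous as well.

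By Lemma~\ref{lem:open}, $E$ takes dense open immersions to quasi-isomorphisms. In an elementary Nisnevich square over a connected smooth scheme, either both open immersions are dense or the \'etale map is an isomorphism. So $E$ has the Mayer--Vietoris property, and hence satisfies Nisnevich descent.

The proper map $(U\times\PP^1)^\an\to U^\an$ has contractible fibers, so $E(U)\simeq E(U\times\PP^1)\simeq E(U\times\mathbb A^1)$. Thus $E$ is $\mathbb A^1$-local. Finally, $M(U\times\PP^1)=M(U)\oplus M(U)(1)[2]$, so $E$ is birational.
\end{proof}

\subsection{The defect of one-cycles}

A primitive $\ell$th root of unity in $k$ gives a map $\tau\colon\Lambda\to\Lambda(1)$. For $N\in\DM(k)$, define
\[
\Gamma(N)=\RHom(\Lambda,N),\qquad
\kappa(N)=\Cone\big(\RHom(\Lambda(1),N)\xrightarrow{\ \tau^*\ }\Gamma(N)\big).
\]
Both functors commute with colimits. We write $\kappa(Y)$ for $\kappa(M(Y))$.

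Suslin and Voevodsky proved that $\Gamma(M(U))$ computes the \'etale homology of $U$ \cite{SV}. By the K\"unneth formula,
\begin{equation}
\label{eq:kunneth}
\Gamma(N\otimes N')\simeq\Gamma(N)\otimes\Gamma(N'),
\end{equation}
and $\Gamma(\tau)$ is an isomorphism. For $Y$ smooth and projective, the map induced by $\tau^*$ is the cycle map
\[
\mathrm{CH}_1(Y,j-2;\Lambda)\longrightarrow H_j^{\text{\'et}}(Y,\Lambda).
\]

The functor $\kappa$ vanishes on $\mathcal T$. Indeed, consider the composition
\[
\Gamma(N)\longrightarrow\RHom(\Lambda(1),N(1))\xrightarrow{\ \tau^*\ }\Gamma(N(1)).
\]
It is an isomorphism by \eqref{eq:kunneth}, and its first map is an isomorphism by cancellation.

\begin{proposition}
\label{prop:curves}
Let $X$ satisfy the hypothesis of Curve Detection, and put $N=\nu\tilde M(X)$. If $F$ is an extension of transcendence degree at most one of an algebraically closed field $k\supset C$, then $N^j(F)=0$ for all $j$.
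\end{proposition}

\begin{proof}
Work in $\DM(k)$, and let $B$ be a smooth projective connected curve. The hypothesis says that $\kappa(\tilde M(X)\otimes M(B))=0$. As $\kappa$ vanishes on the tensor ideal $\mathcal T$, we get $\kappa(N\otimes M(B))=0$. Passing to a direct summand gives $\kappa(N)=0$.

Since $N$ is birational, $\Gamma(N)\simeq\kappa(N)=0$. So $\Gamma(N\otimes M(B))=0$ by \eqref{eq:kunneth}. The definition of $\kappa$ now shows that $\RHom(\Lambda(1),N\otimes M(B))=0$. By duality for $B$ and cancellation,
\[
\RHom(M(B),N)\simeq\RHom(\Lambda(1)[2],N\otimes M(B))=0.
\]
Hence $N^j(k)=0$ and $N^j(k(B))=N^j(B)=0$. A general $F$ is a filtered union of such fields.
\end{proof}

\section{Curve Detection}
\label{sec:detection}

\noindent\textbf{Convention.} In this section, $X$ satisfies the hypothesis of Curve Detection and $N=\nu\tilde M(X)\in\DM(C)$.

\subsection{Vanishing over test fields}

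The first lemma is Suslin's rigidity argument \cite{Suslin}, with existential closedness replacing the divisibility of the Jacobian.

\begin{lemma}
\label{lem:rigid}
Let $F_2/F_1$ be an extension of test fields of transcendence degree one such that $G_{F_2}\to G_{F_1}$ is an isomorphism. Then $N^j(F_1)\to N^j(F_2)$ is surjective.
\end{lemma}

\begin{proof}
A class in $N^j(F_2)$ comes from the function field of a smooth projective geometrically connected curve $Z$ over $F_1$. Since $N$ is birational, the class has the form $z^*s$ with $s\in N^j(Z)$ and $z\in Z(F_2)$.

By Lemma~\ref{lem:ec}, $F_1$ is existentially closed in $F_2$. So $Z$ has an $F_1$-point, which defines a map $a\colon Z\to J$ to the Jacobian. Let $\xi$ be the Kummer class of $a(z)$ in
\[
H^1(F_2,J[\ell])=H^1(F_1,J[\ell]).
\]
Pull back $[\ell]\colon J\to J$ to $Z$ and twist by $\xi$. This gives a cover $Z_\xi\to Z$, defined over $F_1$, such that a point of $Z(F_2)$ lifts to $Z_\xi(F_2)$ exactly when its Kummer class is $\xi$.

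The point $z$ lifts, so $Z_\xi$ has an $F_2$-point, and hence an $F_1$-point. Let $z_1\in Z(F_1)$ be its image. Then $a(z)-a(z_1)\in\ell J(F_2)$. As $Z$ has a rational point, $[z]-[z_1]$ is divisible by $\ell$ in $\operatorname{Pic}(Z_{F_2})$.

Transfers let us evaluate $s$ on divisors of $Z_{F_2}$. By homotopy invariance, this evaluation factors through the Picard group. Since $N^j(F_2)$ is killed by $\ell$, we conclude that $z^*s=z_1^*s$, which comes from $N^j(F_1)$.
\end{proof}

\begin{proposition}
\label{prop:testvanish}
For every test field $F$ and every $j$, we have $N^j(F)=0$.
\end{proposition}

\begin{proof}
Lift a transcendence basis of $\tilde F/\tilde C$ to elements $t_i\in F$, for $i\in I$. The field $P=C(t_i:i\in I)$ has the Gauss valuation. Let $F_1$ be its algebraic closure in $F$.

By Lemma~\ref{lem:ec}(2), every subfield of $F$ that contains $F_1$ and is algebraically closed in $F$ is a test field with Galois group $G_F$. Any class in $N^j(F)$ comes from such a subfield of finite transcendence degree over $F_1$. Repeated use of Lemma~\ref{lem:rigid} shows that it comes from $F_1$. So we may assume that $F$ is algebraic over $P$.

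If $I$ is empty, then $F=C$ and Proposition~\ref{prop:curves} applies. Otherwise, take $C'$ as in Proposition~\ref{prop:bertini}, and put
\[
F'=F\otimes_{P^h}C'(t_0)^h.
\]
This is a henselian valued field that is regular over $F$ and algebraic over $C'(t_0)$. So $N^j(F')=0$ by Proposition~\ref{prop:curves}.

Choose a regular extension $F''$ of $F'$ that is a test field (Lem.~\ref{lem:exist}). Every $s\in N^j(F)$ vanishes over $F''$. It therefore vanishes on some smooth $F$-variety with an $F''$-point. This variety has an $F$-point by Lemma~\ref{lem:ec}(1), and so $s=0$.
\end{proof}

\subsection{Descent}

A morphism $Y\to V$ of projective $C$-schemes is a \textbf{test cover} if $Y(F)\to V(F)$ is surjective for every test field $F$. Test covers are stable under composition and base change. Together with finite disjoint unions, they generate a Grothendieck topology on projective $C$-schemes. By resolution of singularities and noetherian induction, every $V$ has a test cover by a smooth projective scheme.

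\begin{proposition}
\label{prop:local}
Let $V$ be smooth and projective, and let $s\in N^j(V)$. There is a test cover $Y\to V$, with $Y$ smooth, on which $s$ vanishes.
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the set of isomorphism classes of maps $Y\to V$ with $Y$ smooth and projective and $s|_Y=0$.

Suppose $F$ is a test field and $x\in V(F)$. By Proposition~\ref{prop:testvanish}, $x$ factors through a smooth affine variety $U\to V$ with $s|_U=0$. Choose a smooth projective compactification $Y$ of $U$ that maps to $V$. Then $s|_Y=0$ because $N$ is birational. Thus $x$ lifts to some member of $\mathcal I$.

Now assume that no member of $\mathcal I$ is a test cover. For each $Y\in\mathcal I$, pick a test field $F_Y$ and a point $x_Y\in V(F_Y)$ that does not lift to $Y$. Write $Y\le Y'$ if there is a $V$-morphism $Y\to Y'$. Disjoint unions show that $\mathcal I$ is directed, so there is an ultrafilter containing all of the sets $\{Y':Y'\ge Y\}$.

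The ultraproduct $F$ of the fields $F_Y$ is a test field, and the points $x_Y$ define a point of $V(F)$. This point lifts to some $Y_0\in\mathcal I$. By \L o\'s's theorem, $x_Y$ lifts to $Y_0$ for almost all $Y$. But almost all $Y$ satisfy $Y\ge Y_0$, and this contradicts the choice of $x_Y$.
\end{proof}

\begin{proposition}
\label{prop:descent}
Let $Y\to V$ be a test cover with \v Cech nerve $Y_\bullet$. Then $E(V)\to\operatorname{Tot}E(Y_\bullet)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Let $p_n\colon Y_n^\an\to V^\an$ be the projections. It suffices to show that $\Lambda\to\operatorname{Tot}Rp_{\bullet*}\Lambda$ is an isomorphism on each stalk.

Fix $x\in V^\an$, and let $Y_x$ be the fiber over $\cH(x)$. All of the spaces involved are compact and Hausdorff. By proper base change, the stalk of $R^qp_{n*}\Lambda$ is $H^q((Y_x^{n+1})^\an,\Lambda)$, where the power is taken over $\cH(x)$. So we must show that for each $q$ the augmented complex
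\begin{equation}
\label{eq:cech}
0\to H^q(\mathrm{pt},\Lambda)\to H^q(Y_x^\an,\Lambda)\to H^q((Y_x^2)^\an,\Lambda)\to\cdots
\end{equation}
is exact.

By Lemma~\ref{lem:exist}, $\cH(x)$ has a real-valued regular extension $F$ that is a test field. Then $Y_x(F)\ne\varnothing$. Lemma~\ref{lem:section} gives continuous maps
\[
h\colon(Y_x^{n})^\an\to(Y_x\times Y_x^{n})^\an\qquad(n\ge0).
\]
They are sections of the face map $d_0$, and naturality gives $d_{i+1}h=hd_i$. Hence $h^*$ is a contracting homotopy for \eqref{eq:cech}.
\end{proof}

\begin{proof}[Proof of Curve Detection]
Let $\alpha\in H^i(X^\an,\Lambda)$ with $i>0$. By Proposition~\ref{prop:E}, we may regard $\alpha$ as a map $M(X)\to E[i]$. It vanishes on the base point, and $E$ is birational. So it factors as
\[
M(X)\xrightarrow{\ \delta\ }N\xrightarrow{\ \beta\ }E[i].
\]

Forget transfers, and regard $N$ as the presheaf of complexes $V\mapsto\RHom(M(V),N)$ on smooth projective schemes. Let $N'$ be its left Kan extension to all projective $C$-schemes. It agrees with $N$ on smooth schemes, and $\beta$ extends to a map $\beta'\colon N'\to E[i]$. Since every projective scheme has a smooth test cover, Proposition~\ref{prop:local} shows that all cohomology sheaves of $N'$ vanish.

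The presheaf $E$ takes finite disjoint unions to products, so it is a sheaf by Proposition~\ref{prop:descent}. It is bounded below, and hence hypercomplete \cite[Lem.~6.5.2.9]{HTT}. A hypercomplete sheaf receives no nonzero map from a presheaf whose cohomology sheaves vanish. Thus $\beta'=0$. Evaluating on $X$ gives $\alpha=\beta'(\delta)=0$.
\end{proof}

\section{Rationally connected varieties}
\label{sec:rc}

\subsection{One-cycles}

For a complex projective variety $Y$, the Lawson homology group $L_1H_j(Y)$ is the $(j-2)$th homotopy group of the topological group of algebraic one-cycles on $Y$.

\begin{theorem}[{Hu--Wu \cite{HW}}]
\label{thm:HW}
Let $Y$ be a smooth projective rationally connected complex variety. The cycle map $L_1H_j(Y)\to H_j(Y(\CC),\ZZ)$ is an isomorphism for every $j\ge2$.
\end{theorem}

We refer here to the revised version of \cite{HW}; the first version proves surjectivity only in special cases. Tian and Xu treat the lowest degrees by algebraic methods \cite{TX}. They also use Weil restriction, as we do in the next proof, which is our only use of Theorem~\ref{thm:HW}.

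\begin{proposition}
\label{prop:hyp}
A smooth projective rationally connected variety $X$ over $C$ satisfies the hypothesis of Curve Detection for every prime $\ell$.
\end{proposition}

\begin{proof}
Let $k\supset C$ be algebraically closed.

\noindent\textbf{Step 1:} If $Y$ is a smooth projective rationally connected $k$-variety, then $\kappa(\tilde M(Y))=0$.

By rigidity \cite{Suslin}, $\kappa(Y)$ is unchanged by extensions of algebraically closed fields. Descending $Y$ to a countable field, we may assume that $k=\CC$. Then $\mathrm{CH}_1(Y,j-2;\Lambda)$ is the Lawson homology group with coefficients in $\Lambda$, compatibly with the cycle maps \cite[Thm.~9.1]{SV}.

The manifold $Y(\CC)$ is simply connected. So Theorem~\ref{thm:HW} and the universal coefficient sequences show that the cycle map with coefficients in $\Lambda$ is an isomorphism for every $j\ge1$. In degree zero, its source is $0$ and its target is $\Lambda$. Thus $\kappa(Y)\simeq\Lambda$, generated by the class of any point.

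\noindent\textbf{Step 2:} If $B$ is a smooth projective connected curve over $k$, then $\kappa(\tilde M(X_k)\otimes M(B))=0$.

We write $X$ for $X_k$. Choose a finite \'etale map $\pi\colon B^\circ\to U$ between dense open subsets of $B$ and $\PP^1$. Let $R\to U$ be the Weil restriction of $X\times B^\circ$ along $\pi$. Its geometric points are pairs $(u,r)$, where $u\in U$ and $r$ is a function from $\pi^{-1}(u)$ to $X$.

The map $R\to U$ is smooth and projective, and its fibers are powers of $X$. So a smooth projective compactification of $R$ is rationally connected \cite[Cor.~1.3]{GHS}. By Step~1 and the vanishing of $\kappa$ on $\mathcal T$, we have $\kappa(R)\simeq\Lambda$, generated by the class of any point.

Define $\iota\colon X\times B^\circ\to R$ by sending $(x,b)$ to the function on $\pi^{-1}(\pi(b))$ with value $x$ at $b$ and value $x_0$ elsewhere. This is a morphism, because the diagonal of $B^\circ\times_UB^\circ$ is open and closed. Define a finite correspondence in the other direction by
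\[
\rho(u,r)=\sum_{b'\in\pi^{-1}(u)}[(r(b'),b')].
\]
Then
\[
\rho\iota(x,b)=[(x,b)]+\sum_{b'\ne b}[(x_0,b')].
\]

Let $e$ be the projection of $M(X\times B^\circ)$ onto its summand $D=\tilde M(X)\otimes M(B^\circ)$. It kills correspondences supported on $\{x_0\}\times B^\circ$, so $e\rho\iota=e$. Hence $e\rho\colon M(R)\to D$ is a split surjection. But $e\rho$ kills the point $\iota(x_0,b)$, whose class generates $\kappa(R)$. Therefore $\kappa(D)=0$. Since $\kappa$ vanishes on $\mathcal T$, we may replace $B^\circ$ by $B$.
\end{proof}

\subsection{Contractibility}

\begin{lemma}
\label{lem:pi1}
If $X$ is a smooth projective rationally connected variety over $C$, then $X^\an$ is simply connected.
\end{lemma}

\begin{proof}
There are a smooth variety $W$ and a map $g\colon W\times\PP^1\to X$ such that $g(-,0)$ is constant and $q=g(-,\infty)$ is dominant \cite[IV.3]{Kollar}. Passing to a locally closed subvariety of $W$, we may assume that $q$ is finite \'etale of some degree $d$ onto an open set $U\subset X$. The Gauss points of radius $r\in[0,\infty]$ in the fibers of $W\times\PP^1\to W$ give a homotopy from the zero section to the infinity section. So $q^\an\colon W^\an\to X^\an$ is null-homotopic.

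By Lemma~\ref{lem:open}, $\pi_1(U^\an)=\pi_1(X^\an)$. Let $\tilde U$ be the universal cover of $U^\an$, viewed as an analytic space. Its pullback to $W^\an$ is a trivial cover, with one connected component for each element of $\pi_1(X^\an)$. This pullback is also finite \'etale of degree $d$ over the connected space $\tilde U$, so it has at most $d$ components. Thus $\pi_1(X^\an)$ is finite.

The universal cover of $X^\an$ is therefore a connected finite \'etale cover, and it is algebraic by GAGA. Smooth projective rationally connected varieties in characteristic zero are geometrically simply connected, so this cover is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By resolution of singularities, Lemma~\ref{lem:open}, and Theorem~\ref{thm:HL}, we may assume that $X$ is projective.

Suppose first that $K$ is algebraically closed. By Proposition~\ref{prop:hyp} and Curve Detection, $X^\an$ is $\ZZ/\ell\ZZ$-acyclic for every prime $\ell$. Its homology is finitely generated, so it is acyclic over $\ZZ$. It is also simply connected (Lem.~\ref{lem:pi1}) and has the homotopy type of a finite complex. Hence it is contractible.

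For general $K$, Theorem~\ref{thm:HL} now gives a finite Galois extension $L/K$ such that $T=X_L^\an$ is contractible. Put $G=\Gal(L/K)$, so that $X^\an=T/G$. By Floyd's theorem, the quotient of a compact acyclic Hausdorff space by a finite group is acyclic \cite[III.7]{Bredon}. Thus $T/H$ is acyclic over $\ZZ$ for every subgroup $H\subset G$.

It remains to show that $X^\an$ is simply connected. Lift $T\to X^\an$ to the universal cover $\tilde X$. The lift is equivariant for a homomorphism $G\to\pi_1(X^\an)$; let $H$ be its kernel. The group $G/H$ acts freely on $T/H$, because it acts freely on $\tilde X$. So $T/H\to X^\an$ is a connected covering that maps to $\tilde X$, which forces $T/H=\tilde X$. Euler characteristics give
\[
1=\chi(T/H)=|G/H|\cdot\chi(X^\an)=|G/H|.
\]
Therefore $\tilde X=X^\an$, and $X^\an$ is contractible.
\end{proof}

\section{Rationally connected fibrations}
\label{sec:fibrations}

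\begin{proof}[Proof of Theorem~B]
Choose a smooth projective compactification of the generic fiber of $f$, and spread it out. We obtain a dense open set $U\subset Y$ and a smooth projective morphism $g\colon X'\to U$ with rationally connected fibers, such that $X'$ contains $f^{-1}(U)$ as a dense open subset. By Lemma~\ref{lem:open} and Theorem~\ref{thm:HL}, it suffices to prove that $g^\an$ is a weak homotopy equivalence.

The map $g^\an$ is a proper surjection. Its fiber over $y$ is the analytification of a smooth projective rationally connected variety over $\cH(y)$. By Theorem~A, every fiber is contractible.

Consider a torsor on $X'^\an$ under a discrete group. It has a section on each fiber. As the fiber is compact, this section extends to a neighborhood of the fiber. As $g^\an$ is proper, that neighborhood contains the preimage of a neighborhood of $y$. Since the fibers are connected, the torsor descends uniquely to $U^\an$. So pullback is an equivalence on torsors under every discrete group, and $g^\an$ induces an isomorphism of fundamental groups.

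By proper base change, $Rg^\an_*(g^\an)^*\mathcal L=\mathcal L$ for every local system $\mathcal L$ of abelian groups on $U^\an$. Hence $g^\an$ induces an isomorphism on cohomology with arbitrary local coefficients. Whitehead's theorem completes the proof.
\end{proof}

\end{document}
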